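\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathsf{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Driven lattice gases up to the time scale $N^{3/2}$]{Density fluctuations and the tagged particle in driven lattice gases with Gibbs invariant measures: the exact time scale $N^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equilibrium density fluctuation field of a one-dimensional driven lattice gas, seen from the characteristic, keeps its initial value up to times $o(N^{3/2})$. The result holds for every local, conservative and locally irreducible dynamics that preserves a finite range Gibbs measure. No attractiveness, integrability or product structure is assumed. When the flux has nonzero second derivative, this time scale is optimal and the current across a characteristic has variance of exact order $t^{2/3}$. For nearest neighbor exclusion dynamics we deduce a functional central limit theorem for a tagged particle. Its position is given by the initial configuration up to an error $O(t^{1/3})$, and this order is exact under the same condition.
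\end{abstract}

\maketitle

\section{Introduction}

In a driven lattice gas on $\Z$, particles jump over bounded distances, at rates which depend on the nearby configuration and favor one direction. The basic example is the asymmetric simple exclusion process (ASEP). There a particle jumps to an empty neighboring site, at rate $p$ to the right and $q<p$ to the left, and the Bernoulli product measures are invariant. With further interactions the stationary states are usually not product. The standard example is the model of Katz, Lebowitz and Spohn \cite{KLS}, whose stationary states are Ising measures.

For the ASEP in equilibrium, Kipnis \cite{K} proved a central limit theorem for a tagged particle. Ferrari \cite{F} traced its fluctuations back to the initial configuration, and Ferrari and Fontes \cite{FF} obtained the functional version. Behind these results lies the rigid transport of density fluctuations at the characteristic speed. Gon\c{c}alves \cite{G} showed that, on the space scale $N$, this transport and the resulting formula for the tagged particle persist up to times $N^{1+\gamma}$ with $\gamma<1/3$. The conjectured range is $\gamma<1/2$, as part of the Kardar-Parisi-Zhang (KPZ) scaling predicted for driven lattice gases in general, see \cite{S}.

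The exponent $3/2$ is now known for several special models. It follows from exact formulas in the totally asymmetric case \cite{FS}, and from the coupling argument of Bal\'azs and Sepp\"al\"ainen \cite{BS} for the ASEP. See also \cite{BK} for the tagged particle and \cite{A} for the limit law of the current. The coupling argument extends to attractive processes with a microscopic concavity property \cite{BKS}. Quastel and Valk\'o \cite{QV1,QV2} treated exclusion with constant rates and finite range jumps by comparison.

For rates that depend on the configuration, the closest work is \cite{QV3}. It assumes Bernoulli invariant measures and a flux with nonzero second derivative, and places the Laplace transform of the diffusivity between $c\lambda^{-1/4}$ and $C\lambda^{-1/2}$. The conjectured order is $\lambda^{-1/3}$, and the upper bound again corresponds to the time scale $N^{4/3}$. Some Gibbs measures are treated in \cite{GJS}, for weak asymmetry.

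In this paper we obtain the exact time scale, with no logarithmic loss, for all lattice gases with bounded occupation numbers that are locally irreducible and preserve a finite range Gibbs measure. We get matching bounds, at fixed times, for the density field, the Boltzmann-Gibbs Principle, the current, the diffusivity and the tagged particle. We do not identify the limit process at the time scale $N^{3/2}$.

The proof rests on an explicit corrector. Let $h$ be the height function. Let $b$ be the height function of an independent configuration, drawn from the Gibbs measure with a weak convex tilt. The corrector is, roughly, the average over $b$ of $\max(h-b)$. Two smooth solutions of a Hamilton-Jacobi equation conserve the maximum of their difference. For totally asymmetric exclusion this has an exact microscopic form, known as skew time reversibility \cite{MQR}. We find a substitute for every gas in our class. The constraint $h\le b$ is replaced by a signed weight made of $2\times2$ determinants, in the spirit of Karlin and McGregor \cite{KM}. The resulting error sits at the contact points of $h$ and $b$. Its size is governed by three independent paths, that is, by a planar walk in a wedge of angle $2\pi/3$. An expression with three paths also gives the variance of the KPZ equation on a torus \cite{GK}. Our wedge estimate uses the usual perturbation of the Brownian harmonic function, compare \cite{DW}. Our lower bound is a time dependent form of the variational method of \cite{LQSY}.

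Section 2 contains the statements. In Section 3 we derive the upper bounds from the properties of the corrector. Section 4 proves an identity for two height functions, Section 5 estimates their contacts, and Section 6 constructs the corrector. The lower bounds are proved in Section 7, and the tagged particle is treated in Section 8.

\section{Statement of Results}

Fix $K\ge1$. Configurations are elements $\eta$ of $\{0,\dots,K\}^{\Z}$, and $\tau_xf$ is the translate of a function $f$ by $x$. Fix a real local function $U$. For $\lambda\in\R$ there is a unique Gibbs measure with formal weight
\[
\exp\sum_x\big(\lambda\eta(x)-\tau_xU(\eta)\big).
\]
We denote it by $\nu_\alpha$, where $\alpha\in(0,K)$ is its density. From now on $\alpha$ is fixed, and
\[
\chi=\frac{d\alpha}{d\lambda}=\sum_x\Cov_{\nu_\alpha}(\eta(0),\eta(x))>0 .
\]
The process $\eta_t$ has generator
\[
L=\sum_{x\in\Z}L_x,\qquad L_xf(\eta)=\sum_{\eta'}c_x(\eta,\eta')[f(\eta')-f(\eta)].
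\]
Here $L_0$ is a Markov generator which reads and changes only the sites of a finite interval and conserves the number of particles, and $L_x$ is its translate. We make two assumptions.
\begin{itemize}
\item[(H1)] The measure $\nu_\alpha$ is invariant.
\item[(H2)] There is $r_0$ with the following property. Any two configurations that differ by the jump of one particle between $0$ and $1$ are joined by a chain of transitions of the $L_x$, $|x|\le r_0$. Each transition may be used in either direction.
\end{itemize}

These hold for irreducible finite range exclusion and for the one-dimensional gases of \cite{QV3}. They also hold for the model of \cite{KLS}. In that model $K=1$, and $a10d\to a01d$ at rate $1+\delta(1-a-d)+\epsilon(a-d)$, with $|\delta|,|\epsilon|<1$. The interaction is $U=\log\frac{1+\epsilon}{1-\epsilon}\,\eta(0)\eta(1)$.

Let $\E$ be the expectation for the process started from $\nu_\alpha$. Time is not rescaled, and a bar denotes centering. The height function is defined by $h_0(0)=0$, by $h_t(x)-h_t(x-1)=\eta_t(x)$, and by the rule that $h_0(x)-h_t(x)$ is the net number of particles that have crossed the bond $(x,x+1)$. For real $z$ we put $h(z)=h(\lfloor z\rfloor)$. The instantaneous current is the local function $W=-Lh(0)$. Set
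\[
j(\beta)=E_{\nu_\beta}[W],\qquad v=j'(\alpha),\qquad w=W-j(\alpha)-v(\eta(0)-\alpha).
\]
The density fluctuation field acts on Schwartz functions $H\in S(\R)$ by
\[
Y^N_t(H)=\frac1{\sqrt N}\sum_xH\Big(\frac{x-vt}N\Big)(\eta_t(x)-\alpha).
\]

\begin{theorem}\label{th:field}
There is $C$ such that, for all $H\in S(\R)$ and $N,t\ge1$,
\[
\E\Big[\sup_{s\le t}\big(Y^N_s(H)-Y^N_0(H)\big)^2\Big]\le C\|H'\|_2^2\,\frac{t^{4/3}}{N^2}.
\]
If $j''(\alpha)\ne0$ and $H\ne0$, there are $c,\delta,t_0>0$ such that
\[
\E\Big[\big(Y^N_t(H)-Y^N_0(H)\big)^2\Big]\ge c\,\frac{t^{4/3}}{N^2}\qquad\text{for } t_0\le t\le\delta N^{3/2}.
\]
\end{theorem}

Thus, for every $\gamma<1/2$, the field in the time scale $N^{1+\gamma}$ converges to a white noise that is constant in time. If $j''(\alpha)\neq0$, the field keeps its initial value throughout $[0,t_N]$ if and only if $t_N=o(N^{3/2})$. The Boltzmann-Gibbs Principle along the characteristic has the same range.

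\begin{theorem}[Boltzmann-Gibbs Principle]\label{th:bg}
For $H\in S(\R)$ there is $C$ such that, for $1\le t\le N^{3/2}$,
\[
\E\Big[\Big(\frac1{N^{3/2}}\int_0^t\sum_xH\Big(\frac{x-vs}N\Big)\tau_xw(\eta_s)\,ds\Big)^2\Big]\le C\,\frac{t^{4/3}}{N^2}.
\]
If $j''(\alpha)\ne0$ and $H\neq0$, there are $c,\delta,t_0>0$ such that the left side is at least $c\,t^{4/3}/N^2$ for $t_0\le t\le\delta N^{3/2}$.
\end{theorem}

Let $J_t=h_0(0)-h_t(vt)$ be the current across the characteristic, and let $S(x,t)=\Cov(\eta_t(x),\eta_0(0))$.

\begin{theorem}\label{th:current}
We have $\Var(J_t)\le Ct^{2/3}$ for $t\ge1$. If $j''(\alpha)\ne0$, then for all large $t$
\[
\E|\bar J_t|\ge ct^{1/3},\qquad ct^{4/3}\le\sum_x(x-vt)^2S(x,t)\le Ct^{4/3}.
\]
\end{theorem}

The last bounds say that the diffusivity has order $t^{1/3}$.

Suppose now that $K=1$ and that every transition is the jump of one particle to a neighboring site. Start from $\nu_\alpha^*=\nu_\alpha(\,\cdot\mid\eta(0)=1)$, with expectation $\E^*$. Let $X_t$ be the position of the particle that starts at the origin. Put $v_*=j(\alpha)/\alpha$ and $\hat h_t(z)=h_t(z)-\alpha z$, and define $\mathcal R_t$ by
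\begin{equation}\label{eq:tag}
X_t=v_*t-\frac1\alpha\,\hat h_0\big((v_*-v)t\big)+\mathcal R_t .
\end{equation}

\begin{theorem}\label{th:tag}
We have $\E^*[\mathcal R_t^2]\le Ct^{2/3}$ for $t\ge1$. If $j''(\alpha)\ne0$, then $\E^*|\mathcal R_t|\ge ct^{1/3}$ for all large $t$. In all cases, $N^{-1/2}(X_{Nt}-v_*Nt)$ converges weakly, for the locally uniform topology, to a Brownian motion with variance $\chi|v_*-v|/\alpha^2$ per unit time.
\end{theorem}

For the ASEP, $v_*-v=(p-q)\alpha$. Up to $O(1)$, the first two terms in \eqref{eq:tag} then add up to $1/\alpha$ times the initial number of holes in $[0,(p-q)\alpha t]$, which is the formula of \cite{F,G}. When $j''(\alpha)\neq0$, Theorem \ref{th:tag} shows that $\mathcal R_{t_N}/\sqrt N\to0$ in probability exactly when $t_N=o(N^{3/2})$.

We use freely the following classical properties of one-dimensional finite range Gibbs measures \cite{Ge}. They hold uniformly when $\lambda$ is replaced by a bounded field that depends on the site.
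\begin{itemize}
\item The measure is a Markov chain of finite order, with transition probabilities bounded below.
\item The influence of distant spins and the joint cumulants of local functions decay exponentially. Hence local expectations are smooth in the field.
\item Take $n$ consecutive centered functions, bounded by $1$ and of range $m$. The largest partial sum exceeds $a$ with probability at most $Ce^{-ca^2/(nm^2)}$. This is Azuma's inequality after martingale approximation, which also gives the functional central limit theorem.
\end{itemize}
Constants $c,C>0$ may depend on the model, on $\alpha$, and on $H$ when it is fixed.

\section{Density Fluctuations below the time scale $N^{3/2}$}

Write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\nu_\alpha)$, and let
\[
\D(f)=\frac12\sum_xE_{\nu_\alpha}\sum_{\eta'}c_x(\eta,\eta')[f(\eta')-f(\eta)]^2,\qquad
\|V\|_{-1}=\sup_{f\text{ local},\ \D(f)\le1}\langle V,f\rangle .
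\]
Local functions form a core for $L$ \cite{L}, and $\D(f)=-\langle f,Lf\rangle$ on its domain. Both $L$ and $\D$ also make sense for a function of the form $G(h)=ah(0)+f(\eta)$. The Dynkin martingale of such a function has variance $2\D(G)$ per unit time. The next lemma is standard, compare \cite{CLO}.

\begin{lemma}\label{lem:kv}
Let $s\mapsto V_s$ be $C^1$ in $L^2(\nu_\alpha)$, and let $u_s=\int_s^te^{(s'-s)L}V_{s'}\,ds'$. Then
\[
\E\Big[\Big(\int_0^tV_s(\eta_s)ds\Big)^2\Big]=\|u_0\|_2^2+2\int_0^t\D(u_s)ds\le2\int_0^t\|V_s\|_{-1}^2ds .
\]
\end{lemma}

\begin{proof}
The left side equals $2\int_0^t\langle V_s,u_s\rangle ds$. The identity follows from $V_s=-\partial_su_s-Lu_s$. The bound then follows from the Cauchy-Schwarz inequality.
\end{proof}

The main estimate is the following. Its proof occupies Sections 4 to 6.

\begin{proposition}\label{prop:main}
There is $\ell_0$ such that for $\ell\ge\ell_0$ there are functions $G_z=G^\ell_z$ of $h$, $z\in\R$, with the following properties. The difference $G_z-h(0)$ is a function of $\eta$, and it is a $C^1$ curve in the domain of $L$. We have
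\[
LG_z+v\,\partial_zG_z=e_z+V_z,
\]
where $V_z$ is centered and $C^1$ in $L^2(\nu_\alpha)$, and
\begin{equation}\label{eq:main}
\Var(G_z-h(z))\le C\ell,\quad \Var(e_z)\le C\ell^{-2},\quad \D(G_z)+\|V_z\|_{-1}^2\le C\ell^{-1/2}.
\end{equation}
If each function in \eqref{eq:main} is integrated against $\varphi(z)dz$, with $\varphi\in S(\R)$, the same bounds hold with the extra factor $\ell\|\varphi\|_2^2$.
\end{proposition}

\begin{proof}[Proof of the upper bounds]
Let $\Delta_t(\varphi)$ be the centered version of
\[
\int\varphi(z)[h_t(z+vt)-h_0(z)]\,dz.
\]
A summation by parts gives
\begin{equation}\label{eq:YD}
\Delta_t\big(H'(\cdot/N)\big)=-N^{3/2}\big(Y_t^N(H)-Y_0^N(H)\big).
\end{equation}
By Dynkin's formula, $G_{z+vt}(h_t)-G_z(h_0)-\int_0^t(e_{z+vs}+V_{z+vs})(\eta_s)ds$ is a martingale. Hence \eqref{eq:main} and Lemma \ref{lem:kv} give
\[
\Var\big(h_t(z+vt)-h_0(z)\big)\le C(\ell+t\ell^{-1/2}+t^2\ell^{-2}).
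\]
The choice $\ell=\ell_0t^{2/3}$ yields $\Var(J_t)\le Ct^{2/3}$. The integrated bounds give in the same way
\begin{equation}\label{eq:Dup}
\|\Delta_t(\varphi)\|_2^2\le Ct^{4/3}\|\varphi\|_2^2,\qquad t\ge1 .
\end{equation}

Put $\varphi_s(x)=\int_x^{x+1}\varphi(z-vs)dz$. Dynkin's formula for $h$ itself reads
\begin{equation}\label{eq:dynkin}
\Delta_t(\varphi)=M_t+\int_0^t\sum_x\big[v\varphi(x-vs)\bar\eta_s(x)-\varphi_s(x)\tau_x\bar W(\eta_s)\big]ds,
\end{equation}
where $M$ is a martingale with $\E[M_t^2]\le Ct\|\varphi\|_2^2$. By Doob's inequality, the squared oscillation of $\Delta_s(\varphi)$ over a unit time interval has mean at most $C\|\varphi\|_2^2$. By stationarity, \eqref{eq:Dup} applies to all time increments. Dyadic chaining therefore gives
\[
\Big\|\max_{k\le2^m}|\Delta_k(\varphi)|\Big\|_2\le C\sum_{i=0}^m\big(2^{m-i}2^{4i/3}\big)^{1/2}\|\varphi\|_2\le C2^{2m/3}\|\varphi\|_2 .
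\]
With \eqref{eq:YD}, this proves the upper bound of Theorem \ref{th:field}.

Finally let $\varphi=H(\cdot/N)$, and put
\[
\mathcal W_s=\sum_x\varphi(x-vs)\tau_xw,\qquad \mathcal I_t=\int_0^t\mathcal W_s(\eta_s)ds.
\]
Since $\sum_x(\varphi_s(x)-\varphi(x-vs))^2\le C/N$, formula \eqref{eq:dynkin} shows that
\begin{equation}\label{eq:DI}
\|\Delta_t(\varphi)+\mathcal I_t\|_2^2\le C(tN+t^2/N)\le CtN,\qquad t\le N^{3/2}.
\end{equation}
Together with \eqref{eq:Dup}, this gives the upper bound of Theorem \ref{th:bg}.
\end{proof}

\section{An identity for two height functions}

Let $L_x^*$ be the adjoint of $L_x$ in $L^2(\nu_\alpha)$.

\begin{lemma}\label{lem:div}
There is a local function $\phi$ such that $L_x^*1=\tau_{x+1}\phi-\tau_x\phi$.
\end{lemma}

\begin{proof}
The function $f=L_0^*1$ is local and centered. By (H1), its asymptotic variance is $\sum_x\langle f,\tau_xf\rangle=E_{\nu_\alpha}[Lf]=0$. Solve the Poisson equation for the finite Markov chain formed by a sliding window of spins. This writes $f$ as $\tau_1\phi-\phi$ plus a martingale difference. The variance of the martingale difference is the asymptotic variance, so it vanishes.
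\end{proof}

Choose $r$ so that $U$, $L_0$ and $\phi$ involve only the sites in $[-r,r]$. Let $R\ge10r$ be an even integer, to be fixed in Section 5. Divide $\Z$ into the blocks $B_i=((i-1)R,iR]$. The boundary between $B_i$ and $B_{i+1}$ is called the cut $i$.

The interaction terms that straddle a cut contribute a factor $Q(a,a')>0$ to the Gibbs weight. Here $a$ and $a'$ are the configurations on the $2r$ sites on either side. Write the matrix $Q$ as $Q_1Q_2$, where both factors have strictly positive entries. For instance, let $Q_1$ be the identity plus a small multiple of the matrix of ones. Given $\eta$, attach independent \emph{marks} $\kappa_i$ to the cuts, with probabilities $Q_1(a,\kappa)Q_2(\kappa,a')/Q(a,a')$.

The joint weight of spins and marks is a product over the blocks. Therefore the \emph{states} $s_i=(h(iR),\kappa_i)$ form a Markov chain, and the blocks are independent given the states. Let $T$ be the transition matrix of this chain under $\nu_\alpha$.

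Order the states by height, breaking ties by a fixed order on the marks. The \emph{gap} of a pair $(s,s')$ is the height of $s'$ minus that of $s$. For a possible transition of two chains from $(s,s')$ to $(u,u')$, define
\begin{equation}\label{eq:omega}
\omega=\Big(1-\frac{T(s,u')T(s',u)}{T(s,u)T(s',u')}\Big)1_{\{s<s',\,u<u'\}} .
\end{equation}
Then $\omega=0$ if one of the two gaps is negative, and $\omega=1$ if both exceed $KR$. In between, $\omega$ may be negative, and even smaller than $-1$.

\begin{lemma}\label{lem:omega}
\textup{(a)} There is $C_0$, independent of $R$, such that
\[
T(s,u')T(s',u)\le C_0\,T(s,u)T(s',u')\qquad\text{for } s<s',\ u<u'.
\]
\textup{(b)} Two independent chains that start with gap $g\ge0$ make a step with $|\omega|>1$ with probability at most $\varepsilon_Re^{-g/\sqrt R}$, where $\varepsilon_R\to0$ as $R\to\infty$. The same holds for the reversed chains.
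\end{lemma}

\begin{proof}
(a) Marks change the weight of a block by a bounded factor, so only the heights matter. The claim is trivial if the initial heights agree. Otherwise, consider height paths $p,p'$ across the block that contribute to the left side. Then $p(0)<p'(0)$ and $p(R)\ge p'(R)$. Call $x$ admissible if $p'(x)-p(x-1)$ and $p(x)-p'(x-1)$ both lie in $[0,K]$. The first $x$ with $p(x)\ge p'(x)$ is admissible. Exchange the two paths from the first admissible site on. This site remains the first admissible one, so the map is injective. Its image contributes to the right side, and it changes the energy by a bounded amount.

(b) The event requires the ratio in \eqref{eq:omega} to exceed $2$. The mean of that ratio on $\{u<u'\}$ is the probability that the order is reversed in one step, which is at most $Ce^{-cg^2/R}$. This settles the range $g\ge A\sqrt R$ with $A$ large.

For $g\le A\sqrt R$ we use the local limit theorem for finite Markov chains \cite{Ko}. Its aperiodicity condition holds because all words have positive probability. It gives
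\[
T\big((y,\kappa),(y+n,\kappa')\big)=(1+o(1))\frac{p_0(\kappa')}{\sqrt{2\pi\chi R}}\,e^{-(n-\alpha R)^2/(2\chi R)},
\]
uniformly for bounded $(n-\alpha R)/\sqrt R$, where $p_0$ is the law of a mark. So, with probability tending to one, on $\{u<u'\}$ the ratio equals $(1+o(1))e^{-g\tilde g/(\chi R)}\le2$. Here $\tilde g\ge0$ is the new gap.

The ratio is unchanged if $T$ is replaced by the reversed transition matrix, so the same proof applies to the reversed chains.
\end{proof}

Group the generator around the cuts:
\[
\LL_i=\sum_{x=iR-R/2}^{iR+R/2-1}L_x,\qquad \LL_i^*1=\phi_{i+1}-\phi_i,\qquad \phi_i=\tau_{iR-R/2}\phi .
\]
The function $\phi_i$ lives in $B_i$. The operator $\LL_i$ acts inside $B_i\cup B_{i+1}$, at distance more than $2r$ from the cuts $i\pm1$. We apply $\LL_i$ to a function of heights and marks by first averaging over $\kappa_i$. This convention is compatible with averaging over all the marks.

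Let $E_i$ be the conditional expectation under $\nu_\alpha$ that resamples $B_i\cup B_{i+1}$ and $\kappa_i$, given $s_{i-1}$, $s_{i+1}$ and everything outside. The ratio of the conditional weights across a transition of $\LL_i$ is the Gibbs ratio. Hence
\begin{equation}\label{eq:parts}
E_i[\LL_if]=E_i[(\phi_{i+1}-\phi_i)f].
\end{equation}

Now take two marked configurations $\eta,\zeta$, with height functions $h,b$. Assume that the gaps $g_i=b(iR)-h(iR)$ tend to $+\infty$ as $|i|\to\infty$. For $n\in\Z$, let $\omega_i(n)$ be the weight \eqref{eq:omega} of the pair $(h,b+n)$ across $B_i$. Define
\begin{equation}\label{eq:F}
F(h,b)=\sum_{n\in\Z}\Big(1_{\{n\ge0\}}-\prod_i\omega_i(n)\Big).
\end{equation}
The product is $0$ for $n<-\min g$ and $1$ for $n>KR-\min g$. So $F$ is a modification of $-\min g$, the maximum of $h-b$ over the cuts. It satisfies $F(h+1,b)=F(h,b-1)=F(h,b)+1$.

A \emph{contact term at $i$} is an expression
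\[
\sum_na(n)\prod_{k\le i-2}\omega_k(n)\prod_{k\ge i+2}\omega_k(n+n_0),\qquad n_0\in\{-1,0,1\}.
\]
Here $a(n)$ is a function of $g_i+n$ and of the spins and marks from the cut $i-2$ to the cut $i+1$. It is bounded by a constant, and it vanishes unless $|g_i+n|\le6KR$. For example, the change of $F$ under a transition of $\LL_i$ is a contact term at $i$. Below, the superscripts $h$ and $b$ indicate on which configuration an operator acts.

\begin{proposition}\label{prop:id}
We have
\[
\sum_i(\LL_i^h+\LL_i^b)F=\sum_i\Psi_i,\qquad\text{with}\qquad E_i^hE_i^b\Psi_i=0 .
\]
Each $\Psi_i$ is a contact term at $i$, with $a(n)=0$ for $|g_i+n|>4KR$.
\end{proposition}

\begin{proof}
Let $\Phi(s,u)=T(s,u)E[\phi_i\mid s_{i-1}=s,s_i=u]$. Formula \eqref{eq:parts} with $f=1$ says that $T\Phi=\Phi T$. Hence the matrices
\[
\mathbf T=T\otimes T,\qquad \mathbf\Phi=\Phi\otimes T+T\otimes\Phi
\]
commute. Both preserve antisymmetric functions of a pair of states, so their restrictions to these functions commute too.

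Identify an antisymmetric function with its values on ordered pairs. The restriction of $\mathbf T$ then has the entries $T(s,u)T(s',u')-T(s,u')T(s',u)$, so it is the entrywise product $\omega\mathbf T$. Write the restriction of $\mathbf\Phi$ entrywise as $\omega\mathbf\Phi+\delta\mathbf T$, and put $\delta=0$ outside ordered pairs. This is possible by Lemma \ref{lem:omega}(a). Moreover $|\delta|$ is at most $4\|\phi\|_\infty$ times the ratio in \eqref{eq:omega}.

With $\tilde\phi_i=\phi_i(\eta)+\phi_i(\zeta)$, the commutation of the two restrictions reads
\[
E_i^hE_i^b\big[(\tilde\phi_{i+1}-\tilde\phi_i)\omega_i\omega_{i+1}+\omega_i\delta_{i+1}-\delta_i\omega_{i+1}\big]=0 .
\]
By \eqref{eq:parts}, at each level $n$ the function
\[
\psi_i=(\LL_i^h+\LL_i^b)(\omega_i\omega_{i+1})+\omega_i\delta_{i+1}-\delta_i\omega_{i+1}
\]
satisfies $E_i^hE_i^b\psi_i=0$. It is bounded and vanishes for $|g_i+n|>4KR$. Set
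\[
\Psi_i=-\sum_n\psi_i(n)\prod_{k\ne i,i+1}\omega_k(n).
\]
The last product is not affected by $E_i^h$, $E_i^b$ or $\LL_i$. In $\sum_i\Psi_i$ only finitely many terms are nonzero, and those containing $\delta$ telescope to zero.
\end{proof}

We also need the effect of adding a particle. Define the contact terms
\[
\pi_k^\pm=\pm\sum_n\Big(\prod_{m<k}\omega_m(n)\Big)\big[\omega_k(n\pm1)-\omega_k(n)\big]\prod_{m>k}\omega_m(n\pm1).
\]
Telescoping in $k$ and then in $n$ gives $\sum_k\pi_k^\pm=1$. Let $\partial_y$ denote the change caused by adding one particle at $y\in B_i$, with the heights to the left of $y$ held fixed. This leaves $\omega_k$ unchanged for $k\le i-2$, and shifts its level by one for $k\ge i+2$. It affects the laws of the marks $\kappa_{i-1},\kappa_i$ only. Telescoping over $k\ge i$ shows that, after averaging over the marks,
\begin{equation}\label{eq:add}
\partial_y^bF=-\sum_{k\ge i}\pi_k^++\Gamma_y,\qquad
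\partial_y^hF=\sum_{k\ge i}\pi_k^-+\Gamma'_y,
\end{equation}
where $\Gamma_y$ and $\Gamma_y'$ are contact terms at $i$.

\section{Contact estimates}

Fix a smooth, odd, nondecreasing function $\sigma$ with $\sigma=1$ on $[1,\infty)$. Let $\mu_z$ be the Gibbs measure whose field on the block $B_i$ is
\[
\lambda_i=\lambda+\ell^{-1/2}\sigma\big((iR-z)/\ell\big).
\]
A Taylor expansion in the field gives, for every local function $f$,
\begin{equation}\label{eq:response}
E_{\mu_z}[\tau_xf]=E_{\nu_\alpha}[f]+\frac{\chi}{\sqrt\ell}\,\sigma\Big(\frac{x-z}\ell\Big)\frac{d}{d\alpha}E_{\nu_\alpha}[f]+O(\ell^{-1}).
\end{equation}
Let $\eta$ and $\zeta$ be independent, with laws $\nu_\alpha$ and $\mu_z$. We write $\bE$ for the full expectation, and $\bE_z$ for the average over $\zeta$ and all marks at fixed $\eta$.

Let $D=10KR$. By \eqref{eq:response}, outside $[z-\ell,z+\ell]$ the mean gap grows away from $z$ at a rate of order $\ell^{-1/2}$. Apply the Gaussian maximal inequality on the intervals of length $n\ell$ starting at $z$, and sum over $n\ge m$. This gives
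\begin{equation}\label{eq:loc}
\mathbf P(\mathcal A_m^c)\le Ce^{-cm},\qquad
\mathcal A_m=\big\{g_k>g_{\lfloor z/R\rfloor}+5D\text{ whenever }|kR-z|\ge m\ell\big\}.
\end{equation}
In the same way, $\|g_{\lfloor z/R\rfloor}-\min g\|_4\le C\sqrt\ell$.

For a small $\epsilon>0$, chosen below, put
\[
\hat\omega_k(n)=1_{\{g_{k-1}+n\ge0,\ g_k+n\ge0\}}\,\max\{1,|\omega_k(n)|\}\,\big(1+\epsilon1_{\{g_k+n\le3D\}}\big),
\]
and
\[
Z_i=\Big(\sum_{n:\,0\le g_{i-2}+n\le D}\ \prod_{k\le i-2}\hat\omega_k(n)\Big)
\Big(\sum_{n:\,0\le g_{i+1}+n\le D}\ \prod_{k\ge i+2}\hat\omega_k(n)\Big).
\]
Every contact term at $i$ is bounded by $CZ_i$. Also, $Z_i\ne0$ implies $g_i\le\min g+2D$.

\begin{proposition}\label{prop:contact}
One can choose $R$ and $\epsilon$ so that, for all large $\ell$,
\[
\Big\|\sum_iZ_i\Big\|_8\le C,\qquad \|\bE_zZ_i\|_2\le C\ell^{-3/4}e^{-c|iR-z|/\ell}.
\]
\end{proposition}

\begin{proof}
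Let $Z_i'$ be built from the same marked $\eta$ and an independent marked copy $\zeta'$ of $\zeta$. We prove that
\begin{equation}\label{eq:Z}
\bE[Z_i^{16}]\le C\ell^{-1}e^{-c|iR-z|/\ell},\qquad \bE[Z_iZ_i']\le C\ell^{-3/2}e^{-c|iR-z|/\ell}.
\end{equation}
The second bound gives the second claim, by Jensen's inequality. For the first claim, let $\mathcal N$ be the number of $k$ with $Z_k\ne0$. If $Z_i\ne0$, each such $k$ with $|k-i|\ge2$ contributes a factor $1+\epsilon$ to $Z_i$. Hence $Z_i\ge(1+\epsilon)^{\mathcal N-3}$, and so $\sum_iZ_i\le C\max_iZ_i^2$. The first bound in \eqref{eq:Z} then suffices.

The two factors of $Z_i$ are independent given the marks at the cuts $i-2$ and $i+1$. We treat the right factor, uniformly in these marks. The left factor is handled with the reversed chains. After a shift of the level, we have one gap $g$, or two gaps $g,g'$, which start in $[0,D]$ at the site $x_0=(i+1)R$. Count the steps from there. In the two cases put, respectively,
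\[
\Omega_k=\hat\omega_k^{32},\quad \beta=\tfrac12,\qquad\text{and}\qquad \Omega_k=(\hat\omega_k\hat\omega_k')^{16},\quad\beta=\tfrac34 .
\]
Since $\hat\omega$ takes its values in $\{0\}\cup[1,\infty)$, it is enough to show that
\begin{equation}\label{eq:half}
\bE\prod_{k\ge1}\Omega_k^{1/2}\le C\ell^{-\beta}e^{-c(z-x_0)^+/\ell}.
\end{equation}

\emph{Step 1: the choice of $R$.}
Let $q(g)=\min\{1/4,\epsilon_0e^{-g/\sqrt R}\}$, with $\epsilon_0<1/4$. When both configurations have law $\nu_\alpha$, one step of the gap divided by $\sqrt R$ tends in law to a centered Gaussian of variance $2\chi$. Its exponential moment is $e^\chi>1$. For $g\ge0$ we have
\[
q(\tilde g)\ge q(g)\min\big\{e^{(g-\tilde g)/\sqrt R},\,1/(4\epsilon_0)\big\}.
\]
So there are $\epsilon_0,c_1>0$ such that, for all large $R$, a step from any pair of states with gap $g\ge0$ satisfies the first of the inequalities
\begin{equation}\label{eq:step}
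E[q(\tilde g)]\ge(1+3c_1)q(g),\qquad E[(\hat\omega^{32}-1)^+]\le c_1q(g).
\end{equation}
By Lemma \ref{lem:omega}, the second inequality holds if we take $R$ large and then $\epsilon$ small. Both are now fixed, and constants may depend on them. The steps are bounded. Under $\mu_z$ their transition probabilities have density $1+O(\ell^{-1/2})$ with respect to the stationary ones.

\emph{Step 2: absorbing the weights.}
Let $q_k$ be the sum of $q$ over the one or two gaps at step $k$, so that $q_k\le1/2$. Let $f_k>0$ be adapted and let $0\le a<1$. Suppose that, as long as the gaps are nonnegative,
\[
|f_{k+1}/f_k-1|\le\epsilon_1,\qquad \bE[f_{k+1}\mid\mathcal F_k]\le(1-a)f_k .
\]
If $\epsilon_1$ is small and $\ell$ is large, \eqref{eq:step} gives
\begin{align*}
\bE[\Omega_{k+1}f_{k+1}(1-q_{k+1})\mid\mathcal F_k]
&\le\bE\big[f_{k+1}\big(1-q_{k+1}+(\Omega_{k+1}-1)^+\big)\mid\mathcal F_k\big]\\
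&\le f_k(1-a-q_k).
\end{align*}
For two gaps we used $(xy-1)^+\le(x^2-1)^++(y^2-1)^+$. Hence
\begin{equation}\label{eq:super}
(1-a)^{-k}\,\Omega_1\cdots\Omega_k\,f_k(1-q_k)
\end{equation}
is a supermartingale. The choice $f=1$, $a=0$ shows that $\bE\prod_k\Omega_k\le2$ from any starting point.

\emph{Step 3: test functions.}
Add a large constant $M$ to each gap. Apply a linear map that makes the stationary asymptotic covariance per step equal to the identity, and call the result $\mathsf x_k$. Two gaps share the path $h$, so their asymptotic correlation is $1/2$. The positive quadrant therefore becomes a wedge of angle $2\pi/3$. We write it as $\{|\theta|\le\pi/3\}$ in polar coordinates $(\rho,\theta)$.

We solve two Poisson equations for the stationary chain of marks. The first gives $a_1(\kappa)$ such that $\tilde{\mathsf x}_k=\mathsf x_k+a_1(\kappa_k)$ is a martingale under the stationary law. Its conditional covariance $\mathsf C(\kappa)$ has mean $\mathrm{Id}$. The second gives a matrix $a_2(\kappa)$ whose conditional mean increment is $\mathrm{Id}-\mathsf C(\kappa)$. For a smooth $f$ set
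\[
f_k=f(\tilde{\mathsf x}_k)+\tfrac12\operatorname{tr}\big(a_2(\kappa_k)\nabla^2f(\tilde{\mathsf x}_k)\big).
\]
Under the actual law, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\bE[f_{k+1}-f_k\mid\mathcal F_k]=\tfrac12\Delta f(\tilde{\mathsf x}_k)+O\big(|\nabla^3f|+\ell^{-1/2}(|\nabla f|+|\nabla^2f|)\big),
\end{equation}
where the derivatives in the error are maximized over a bounded neighborhood.

For one gap, take $f(x)=x-A\ell^{-1/2}x^2$ and write $\rho=x$. For two gaps, take
\[
f=\rho^{3/2}\cos\tfrac{3\theta}2+\rho(2\cos\theta-1)-A\ell^{-1/2}\rho^{5/2}\big(\cos2\theta+\tfrac14\big).
\]
We work in the region $A\rho\le c_2\sqrt\ell$, where $c_2$ is a small absolute constant. In the wedge, $0\le\cos2\theta+\frac12\le C\cos\frac{3\theta}2$. The second function therefore satisfies
\begin{gather*}
f\ge c\rho^{3/2}\cos\tfrac{3\theta}2+cA\ell^{-1/2}\rho^{5/2},\qquad |\nabla^mf|\le C\rho^{3/2-m}\quad(0\le m\le3),\\
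\Delta f=-\frac1\rho-A\ell^{-1/2}\rho^{1/2}\Big(\frac94\cos2\theta+\frac{25}{16}\Big)\le-\frac1\rho-\frac7{16}A\ell^{-1/2}\rho^{1/2},
\end{gather*}
for $\rho\ge1$, with constants independent of $A$ and $M$.

Up to and including the first step at which a gap is negative, the walk is at distance at least $cM$ from the sides. So $f\ge cM\rho^{1/2}$, and $f_{k+1}/f_k=1+O(1/M)$. Choose $A$ large, then $M$ large, and then $\ell$ large. By \eqref{eq:taylor}, the hypotheses of Step 2 hold in our region with $a=1/\ell$. The same is true for one gap, where $f$ is comparable to $x$ and $f''=-2A\ell^{-1/2}$.

Let $\tau$ be the first step at which $A\rho\ge c_2\sqrt\ell/2$. Then $f_0\le C$, and $f_\tau\ge c\ell^\beta$ if no gap has been negative. Stopping \eqref{eq:super} at $\tau$ gives
\begin{equation}\label{eq:stop}
\bE\big[e^{\tau/\ell}\,\Omega_1\cdots\Omega_\tau\big]\le C\ell^{-\beta}.
\end{equation}

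\emph{Step 4: the remaining product.}
At step $\tau$ the gaps are at most $C\sqrt\ell$. To the left of $z-\ell$ their drift per site is at most $-c\ell^{-1/2}$. By the Gaussian bound, they stay nonnegative with conditional probability at most $C\exp(-c(z-x_0-\tau R)^+/\ell)$. By the Cauchy-Schwarz inequality and the last statement of Step 2, the conditional mean of $\prod_{k>\tau}\Omega_k^{1/2}$ obeys a bound of the same form. Decrease $c$ so that $cR\le1$. Then \eqref{eq:stop} implies \eqref{eq:half}.
\end{proof}

\section{Construction of the corrector}

We start with two lemmas. The first expresses a covariance through the differences $\partial_yf(\zeta)=f(\zeta+\delta_y)-f(\zeta)$.

\begin{lemma}\label{lem:cov}
Let $\mu$ be $\nu_\alpha$ or $\mu_z$. Let $\psi$ depend on the spins in an interval $\Lambda$ of bounded length, and let $\Lambda_n$ be the $n$-neighborhood of $\Lambda$. For $f\in L^2(\mu)$,
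\[
\Cov_\mu(f,\psi)=\sum_{n\ge0}\sum_{y\in\Lambda_n}E_\mu[\xi_{y,n}\,\partial_yf].
\]
The function $\xi_{y,n}$ does not depend on $f$. It depends only on the spins in $\Lambda_{n+2r}$, vanishes when $\zeta(y)=K$, and is bounded by $Ce^{-cn}\|\psi\|_\infty$.
\end{lemma}

\begin{proof}
Let $\psi_n$ be the conditional mean of $\psi$ given the spins outside $\Lambda_n$, and let $\psi_{-1}=\psi$. The differences $d_n=\psi_{n-1}-\psi_n$ are bounded by $Ce^{-cn}\|\psi\|_\infty$ and add up to $\bar\psi$. If $\zeta'$ is obtained by resampling $\zeta$ in $\Lambda_n$, then
\[
E_\mu[fd_n]=E[d_n(\zeta)(f(\zeta)-f(\zeta'))].
\]
Pass from $\zeta'$ to $\zeta$ by correcting the sites from left to right, one particle at a time. While the site $y$ is being corrected, the configuration equals $\zeta$ on its left and $\zeta'$ on its right. The interaction has finite range, so the law of this configuration has a bounded density with respect to $\mu$. Collecting the coefficient of $\partial_yf$ defines $\xi_{y,n}$.
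\end{proof}

\begin{lemma}\label{lem:dec}
Let $\mathcal Y_z$ be either $F-h(z)+b(z)$, or a sum of contact terms multiplied by functions of $\zeta$. If $\|\mathcal Y_z\|_4\le a$ for all $z$, then
\[
\big|\Cov(\bE_z\mathcal Y_z,\bE_{z'}\mathcal Y_{z'})\big|\le Ca^2e^{-c|z-z'|/\ell}.
\]
Consequently, $\Var\big(\int\varphi(z)\bE_z\mathcal Y_z\,dz\big)\le Ca^2\ell\|\varphi\|_2^2$.
\end{lemma}

\begin{proof}
Resample $\eta$ outside the window $|x-z|\le(m+1)\ell$. Keep $\zeta$ and its marks, and keep the marks of $\eta$ whose law is unchanged. Suppose that $\mathcal A_m$ holds before and after the resampling. Then all nonzero contact terms lie inside the window. At the levels that contribute, all factors $\omega_k(n)$ that reach outside the window equal $1$. So $\mathcal Y_z$ is unchanged.

By \eqref{eq:loc} and H\"older's inequality, $\bE_z\mathcal Y_z$ is therefore within $Cae^{-cm}$ in $L^2$ of its conditional mean given the window. Choose $m$ to be a small multiple of $|z-z'|/\ell$, and use the exponential mixing of $\nu_\alpha$.
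\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Normalize $b(0)=0$ and define
\[
G_z(h)=\bE_z[F(h,b)].
\]
We write $\equiv$ for equality up to a term that does not depend on $h$.

\emph{The size of $G_z$.}
From \eqref{eq:F} we have $|F+\min g|\le C(1+\sum_iZ_i)$. Hence $\|F-h(z)+b(z)\|_4\le C\sqrt\ell$. Lemma \ref{lem:dec} gives both bounds on $G_z-h(z)$.

A transition of $\LL_i$ changes $G_z$ by at most $C\bE_zZ_i$. Proposition \ref{prop:contact} and Young's inequality give
\begin{equation}\label{eq:sumZ}
\sum_i\|\bE_zZ_i\|_2^2\le C\ell^{-1/2},\qquad
\sum_i\Big(\int|\varphi(z)|\,\|\bE_zZ_i\|_2\,dz\Big)^2\le C\ell^{1/2}\|\varphi\|_2^2 .
\end{equation}
These imply the bounds on $\D$.

The function $f=G_z-h(0)$ satisfies $\sum_x\|L_xf\|_2<\infty$. For a local $f'$ and large $m$, Lemma \ref{lem:div} gives
\[
\sum_{|x|\le m}\langle f',L_xf\rangle=\langle L^*f',f\rangle+\langle ff',\tau_{m+1}\phi-\tau_{-m}\phi\rangle .
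\]
The last term tends to zero by mixing. Here $L^*$ generates the reversed gas, and local functions form a core for it. So $f$ is in the domain of $L$, and $Lf=\sum_xL_xf$. The density $d\mu_{z'}/d\mu_z$ is a local function that is smooth in $z'$. This gives the required regularity in $z$, for $G_z$ and for $V_z$ below.

\emph{The term $V_z$.}
By Proposition \ref{prop:id},
\[
LG_z=\sum_i\bE_z[\Psi_i]-\sum_i\bE_z[\LL_i^bF].
\]
Define $V_z=\sum_i\bE_z[E_i^b\Psi_i]$. For a local function $f$ of $\eta$, let $f^{(i)}$ be its average over the configurations of $B_i\cup B_{i+1}$ with the same number of particles. Since $E_i^hE_i^b\Psi_i=0$,
\[
\big|\langle\bE_z[E_i^b\Psi_i],f\rangle\big|=\big|\bE[(f-f^{(i)})E_i^b\Psi_i]\big|\le C\|f-f^{(i)}\|_2\|\bE_zZ_i\|_2 .
\]
By (H2), the configurations in this average are joined by chains of transitions of bounded length in a bounded neighborhood. The Gibbs ratios along these chains are bounded. Hence $\sum_i\|f-f^{(i)}\|_2^2\le C\D(f)$. The bounds on $\|V_z\|_{-1}$ follow from \eqref{eq:sumZ}.

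We have $\lambda_{i+1}-\lambda_i=O(\ell^{-3/2})$. So the conditional law of the two blocks under $\mu_z$ has density $1+O(\ell^{-3/2})$ with respect to the law used in $E_i^b$. Therefore
\begin{equation}\label{eq:small}
\sum_i\bE_z[\Psi_i]=V_z+\ell^{-3/2}\,\bE_z\sum_i\Psi_i',
\end{equation}
where $\Psi_i'$ is a contact term at $i$.

\emph{The term $e_z$.}
Take the adjoint of $\LL_i$ in $L^2(\mu_z)$ and apply it to $1$. The result is $\phi_{i+1}-\phi_i$ plus a local function of size $O(\lambda_{i+1}-\lambda_i)$. When we sum over $i$, the first part telescopes, and its boundary terms have vanishing covariance with any $f\in L^2(\mu_z)$. Also, $\partial_zE_{\mu_z}[f]$ is the covariance of $f$ with $\sum_i\partial_z\lambda_i\sum_{y\in B_i}\zeta(y)$. Thus, for $f\in L^2(\mu_z)$,
\begin{equation}\label{eq:Xi}
v\,\partial_zE_{\mu_z}[f]-\sum_iE_{\mu_z}[\LL_if]=\Cov_{\mu_z}(f,\Xi)=\sum_yE_{\mu_z}[\xi_y\,\partial_yf].
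\end{equation}
Here $\Xi$ is a sum of local functions of size $O(\ell^{-3/2})$, one for each block within distance $2\ell$ of $z$. The functions $\xi_y=O(\ell^{-3/2})$ are obtained from Lemma \ref{lem:cov} by summing over these local functions and over $n$.

Let $\Upsilon_k=\sum_{y\le kR}\xi_y$. We claim that
\begin{equation}\label{eq:Ups}
\big\|\sup_k|\Upsilon_k|\big\|_8\le C/\ell .
\end{equation}
For the centered sums, apply the Gaussian maximal inequality to each level $n$ of Lemma \ref{lem:cov}. That level has $O(\ell+n)$ terms, of range $O(n+1)$ and size $O(\ell^{-3/2}e^{-cn})$. The total is $O(1/\ell)$.

For the means, take $f=b(kR)-b(mR)$ in \eqref{eq:Xi}. This gives
\[
E_{\mu_z}[\Upsilon_k-\Upsilon_m]=v\,\partial_zE_{\mu_z}[f]+E_{\mu_z}[\tau_{kR}W-\tau_{mR}W].
\]
By \eqref{eq:response}, the last term is $v\chi(\lambda_k-\lambda_m)+O(1/\ell)$. On the other hand,
\[
\partial_z\lambda_i=-\ell^{-3/2}\sigma'\Big(\frac{iR-z}\ell\Big),\qquad
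\sum_x\Cov_{\mu_z}(\zeta(x),\zeta(y))=\chi+O(\ell^{-1/2}),
\]
and the covariances decay exponentially. Hence $\partial_zE_{\mu_z}[f]=-\chi(\lambda_k-\lambda_m)+O(1/\ell)$. The two main terms cancel, and letting $m\to-\infty$ proves \eqref{eq:Ups}.

Now apply \eqref{eq:Xi} to the average of $F$ over the marks, at fixed $h$. Restoring $b(0)=0$ after a transition, or after adding a particle, only contributes terms independent of $h$. So \eqref{eq:add} and \eqref{eq:small} yield
\[
e_z:=LG_z+v\partial_zG_z-V_z\equiv\bE_z\Big[-\sum_k\pi_k^+\Upsilon_k+\sum_y\xi_y\Gamma_y+\ell^{-3/2}\sum_i\Psi_i'\Big].
\]
The integrand is bounded by $C(\sup_k|\Upsilon_k|+\ell^{-3/2})\sum_iZ_i$. By \eqref{eq:Ups} and Proposition \ref{prop:contact}, its $L^4$ norm is at most $C/\ell$. Lemma \ref{lem:dec} gives both bounds on $e_z$.
\end{proof}

\section{Density Fluctuations at the time scale $N^{3/2}$}

We first show that the corrector detects the curvature of the flux.

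\begin{lemma}\label{lem:curv}
There is $c_*>0$ with the following property. Fix $H\in S(\R)$, and let $\varphi$ be a translate of $H(\cdot/N)$. As $\ell\to\infty$ and $\ell/N\to0$,
\[
\Cov\Big(G_z^\ell-h(z),\sum_x\varphi(x)\tau_xw\Big)=\sqrt\ell\,\big(c_*j''(\alpha)\varphi(z)+o(1)\big),
\]
uniformly in $z$ and in the translate.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cov} to $\nu_\alpha$ and $w$, and put $\xi=\sum_{y,n}\tau_{-y}\xi_{y,n}$. The first two derivatives of the mean of $w$ with respect to $\lambda$ are $0$ and $\chi^2j''(\alpha)$. Take for $f$ the centered number of particles in a growing interval, and then its square. We find
\begin{equation}\label{eq:xi}
E_{\nu_\alpha}[\xi]=0,\qquad \sum_x\Cov(\xi,\eta(x))=\tfrac12\chi^2j''(\alpha).
\end{equation}
For $\sum_x\varphi(x)\tau_xw$, the coefficient of $\partial_yf$ is $\varphi(y)\tau_y\xi+O(1/N)$. By \eqref{eq:add}, \eqref{eq:loc} and Proposition \ref{prop:contact}, the covariance in the statement equals
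\begin{equation}\label{eq:covsum}
\bE\Big[\sum_k\pi_k^-\sum_{z<y\le kR}\varphi(y)\tau_y\xi\Big]+O(1).
\end{equation}
The inner sum is oriented: for $kR<z$ it means minus the sum over $kR<y\le z$.

Consider the partial sums of $\eta-\alpha$, $\zeta-\alpha$ and $\tau_y\xi$ from $z$ to $z+\ell u$, divided by $\sqrt\ell$. By the functional central limit theorem, \eqref{eq:response} and \eqref{eq:xi}, they converge jointly to
\[
\beta_1(u),\qquad \beta_2(u)+\chi\int_0^u\sigma,\qquad \tfrac12\chi j''(\alpha)\beta_1(u)+\beta_3(u).
\]
The $\beta_i$ are independent two-sided Brownian motions. The first two have variance $\chi$, and the third may be degenerate.

If $\pi_k^-\neq0$, then $g_k\le\min g+2D$. By \eqref{eq:loc}, the corresponding points $(kR-z)/\ell$ all converge to the almost surely unique maximizer $u^*$ of $\beta_1(u)-\beta_2(u)-\chi\int_0^u\sigma$. Moreover $\sum_k\pi_k^-=1$, and $\sum_k|\pi_k^-|$ is bounded in $L^8$. By \eqref{eq:loc} and the maximal inequality, the integrand in \eqref{eq:covsum} divided by $\sqrt\ell$ is bounded in $L^2$. So the lemma holds with $c_*=\frac12\chi E[\beta_1(u^*)]$.

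Finally, $\beta_1+\beta_2$ is independent of $u^*$. Hence $E[\beta_1(u^*)]=\frac12E[(\beta_1-\beta_2)(u^*)]$. This is positive, because the maximum is positive and $\int_0^u\sigma\ge0$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{th:field} and \ref{th:bg}]
Assume $j''(\alpha)\ne0$. Let $\varphi=H(\cdot/N)$ with $H\ne0$, and recall $\mathcal W_s$ and $\mathcal I_s$ from Section 3. Take $\ell$ large and $\ell/N$ small, and put $t_1=\ell^{3/2}$. Let $f_s$ be the centered version of
\[
\int\varphi(z)\big(G^{4\ell}_{z+vs}-G^\ell_{z+vs}\big)dz .
\]
It is a function of $\eta$. By Lemma \ref{lem:curv},
\[
\Big|\int_0^{t_1}\langle f_s,\mathcal W_s\rangle ds\Big|\ge ct_1N\sqrt\ell=cN\ell^2 .
\]
By Proposition \ref{prop:main}, $(\partial_s+L)f_s=\tilde e_s+\tilde V_s$ with both terms centered, and
\[
\|f_s\|_2^2\le CN\ell^2,\qquad\|\tilde e_s\|_2^2\le CN/\ell,\qquad\D(f_s)+\|\tilde V_s\|_{-1}^2\le CN\sqrt\ell .
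\]

Let $u_s$ be the function of Lemma \ref{lem:kv} for $\mathcal W$ on $[0,t_1]$, and let $\Sigma=\sup_{s\le t_1}\|\mathcal I_s\|_2$. Then $\|u_s\|_2\le2\Sigma$ and $2\int_0^{t_1}\D(u_s)ds\le\Sigma^2$. Integrate by parts in time, and use $-\langle f,Lu\rangle=\langle Lf,u\rangle+2\D(f,u)$. We obtain
\[
\int_0^{t_1}\langle f_s,\mathcal W_s\rangle ds=\langle f_0,u_0\rangle+\int_0^{t_1}\big[\langle\tilde e_s+\tilde V_s,u_s\rangle+2\D(f_s,u_s)\big]ds .
\]
The right side is at most $C\sqrt N\,\ell\,\Sigma$ in absolute value. Hence $\Sigma\ge c\sqrt N\,t_1^{2/3}$.

Write $d(s)=\|\Delta_s(\varphi)\|_2/\sqrt N$. By \eqref{eq:DI}, there is $s\le t_1$ with $d(s)\ge c_3t_1^{2/3}$. It remains to pass to a prescribed time $t$. Translating $\varphi$ by less than one site changes $d$ by at most a constant. So stationarity gives $d(s+s')\le d(s)+d(s')+C$. Take $t_1=At$, and split $s$ into at most $A$ intervals of length $t$ and a shorter one. The upper bound applies to the shorter interval, and we get
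\[
c_3A^{2/3}t^{2/3}\le A\,d(t)+Ct^{2/3}+CA .
\]
Fix $A$ large. Then $d(t)\ge ct^{2/3}$ for $t_0\le t\le\delta N^{3/2}$, with suitable $t_0$ and $\delta$. By \eqref{eq:DI}, this proves the lower bound of Theorem \ref{th:bg}. Applied to $H'$ and combined with \eqref{eq:YD}, it proves the lower bound of Theorem \ref{th:field}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:current}]
The variance bound was proved in Section 3. Assume $j''(\alpha)\neq0$, fix $H\ne0$, and take $N=\lceil(t/\delta)^{2/3}\rceil$. The variable $Y_t^N(H)-Y_0^N(H)$ has $L^2$ norm at least $c$. By stationarity its $L^4$ norm is at most $C$. So its $L^1$ norm is at least $c$. By \eqref{eq:YD} and translation invariance,
\[
cN^{3/2}\le\big\|\Delta_t(H'(\cdot/N))\big\|_1\le CN(\E|\bar J_t|+1).
\]
Thus $\E|\bar J_t|\ge ct^{1/3}$ for large $t$.

For fixed $t$, the function $S(\cdot,t)$ decays exponentially, by mixing and the finite speed of propagation. Its total mass is $\chi$, by the conservation law. Expanding the square and using Taylor's formula, we get
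\[
\lim_{N\to\infty}N^2\,\E\big[(Y_t^N(H)-Y_0^N(H))^2\big]=\|H'\|_2^2\sum_x\big[(x-vt)^2S(x,t)-x^2S(x,0)\big].
\]
The remaining bounds follow from Theorem \ref{th:field}.
\end{proof}

\section{Dependence on the initial configuration and Central Limit Theorem for the Tagged Particle}

\begin{proof}[Proof of Theorem \ref{th:tag}]
Since $\nu_\alpha^*\le\nu_\alpha/\alpha$, upper bounds under $\E$ carry over to $\E^*$. Let
\[
A_t=h_t(v_*t)-\hat h_0\big((v_*-v)t\big).
\]
Up to a bounded error, $A_t$ is a translate of $-\bar J_t$. So $\|A_t\|_2\le Ct^{1/3}$ and $\|h_t(v_*t)\|_2\le C\sqrt t$.

Particles keep their order, so $h_t(X_t)=0$. This identity can be written as
\[
\alpha\mathcal R_t+A_t=\alpha(X_t-v_*t)+h_t(v_*t)=\hat h_t(v_*t)-\hat h_t(X_t).
\]
By stationarity and the Gaussian bound, every moment of
\[
\Theta_t=\sup_z\frac{|\hat h_t(z)-\hat h_t(v_*t)|}{(1+|z-v_*t|)^{3/5}}
\]
is bounded uniformly in $t$. The identity first gives $|X_t-v_*t|\le C(1+|h_t(v_*t)|+\Theta_t^{5/2})$, and then
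\begin{equation}\label{eq:RA}
|\alpha\mathcal R_t+A_t|\le C\Theta_t\big(1+|h_t(v_*t)|+\Theta_t^{5/2}\big)^{3/5}.
\end{equation}
By H\"older's inequality, the right side has $L^2$ norm $O(t^{3/10})$. Since $3/10<1/3$, the upper bound on $\mathcal R_t$ follows.

For the lower bound, note that a translation by $k$ sites changes $A_t$ by at most $Ck$. Averaging over $1\le k\le m$ gives
\[
\alpha\E^*|A_t|\ge\E\Big[|A_t|\,\frac1m\sum_{k=1}^m\eta_0(k)\Big]-Cm\ge\alpha\E|A_t|-\frac{Ct^{1/3}}{\sqrt m}-Cm .
\]
Fix $m$ large. Theorem \ref{th:current} and \eqref{eq:RA} then give $\E^*|\mathcal R_t|\ge ct^{1/3}$ for large $t$.

The term $\hat h_0$ in \eqref{eq:tag} obeys the functional central limit theorem with variance $\chi$. So it remains to prove that $N^{-1/2}\sup_{t\le N}|\mathcal R_t|\to0$ in probability. We use two grids in $[0,N]$: a coarse one of mesh $N^{7/10}$ and a fine one of mesh $N^{12/25}$. Fix $\varepsilon>0$.

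By Chebyshev's inequality, $|A_s|$ exceeds $\varepsilon\sqrt N$ somewhere on the coarse grid with probability $O(N^{3/10+2/3-1})=o(1)$.

Let $t$ be a point of the fine grid, and let $s$ be the last coarse point before it. Up to $O(1)$, the difference $A_t-A_s$ is a sum of three centered terms. The first is the increment $h_t(v_*t)-h_s(v_*t-v(t-s))$ along a characteristic, with variance $O(N^{7/15})$. It exceeds $\varepsilon\sqrt N$ for some $t$ with probability $O(N^{13/25+7/15-1})=o(1)$. The other two terms are sums of $O(N^{7/10})$ occupation variables at the times $s$ and $0$. The Gaussian bound controls them.

Hence $A_t=o(\sqrt N)$ and $h_t(v_*t)=O(\sqrt N)$ in probability, uniformly on the fine grid. With probability tending to one, $\Theta_t\le N^{1/100}$ on that grid. So \eqref{eq:RA} gives $\mathcal R_t=o(\sqrt N)$ there. The tagged particle jumps at a bounded rate. A Poisson tail bound therefore shows that, with probability tending to one, $\mathcal R_t$ varies by $O(N^{12/25})$ between any two consecutive fine points. This completes the proof.
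\end{proof}

\end{document}
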